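\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inter}{int}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ipr}[2]{\langle #1, #2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eucl}{\mathbb{E}}
\newcommand{\epsi}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{mstheorem}{Motzkin--Straus Theorem}

\begin{document}

\title[Chromatic numbers and Vitali's lemma]{Exponential improvements for the chromatic number of space and Vitali's covering lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{chromatic number} of a normed space is the least number of colours needed to colour its points so that points at distance $1$ receive different colours.
We show that the chromatic number of $d$-dimensional Euclidean space is at most $(\frac{3\sqrt3}{2}+o(1))^d$, where $\frac{3\sqrt3}{2}=2.598\ldots$.
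This lowers the base in the bound $(3+o(1))^d$ of Larman and Rogers (Mathematika \textbf{19} (1972), 1--24).
For an arbitrary $d$-dimensional normed space we obtain $(3+o(1))^d$, in place of Kupavskii's $(4+o(1))^d$.
The same method replaces the constant $3^d$ in Vitali's covering lemma for Euclidean balls by $(\frac{3\sqrt3}{2}+o(1))^d$.
We also show that a smaller base in Vitali's lemma, or for colourings of the kind used here, would give an exponential improvement of the classical lower bound for kissing numbers.
\end{abstract}

\maketitle

\section{Notation}
Throughout, $X$ is $\R^d$ with a norm $\norm{\cdot}$, origin $o$ and closed unit ball $B$, and $B(x,r)=x+rB$.
We write $\eucl^d$ for Euclidean space, with norm $\abs{\cdot}$ and inner product $\ipr{\cdot}{\cdot}$, and $\vol$ for Lebesgue measure.
All asymptotic notation refers to $d\to\infty$.
The \emph{kissing number} $\tau_d$ is the largest number of unit vectors in $\eucl^d$ with pairwise angles of at least $\pi/3$.

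Two standard facts will be needed.
The \emph{Brunn--Minkowski inequality} \cite{BZ} states that
\[\vol(A+A')^{1/d}\geq\vol(A)^{1/d}+\vol(A')^{1/d}\]
for nonempty compact $A,A'\subset\R^d$.
By \emph{Auerbach's lemma} \cite{Thompson}, any $X$ has linear coordinates in which
\begin{equation}\label{auerbach}
\max_i\abs{x_i}\leq\norm{x}\leq\sum_i\abs{x_i}\quad\text{for all }x\in X.
\end{equation}

\section{Introduction}

\subsection{Chromatic numbers}
The \emph{chromatic number} $\chi(X)$ is the smallest number of sets into which $X$ can be partitioned so that none of them contains two points at distance $1$.
Erd\H{o}s asked how fast $\chi(\eucl^d)$ grows.
Frankl and Wilson \cite{FW} showed that the growth is exponential, and Raigorodskii \cite{Rai} obtained the lower bound $(1.239\ldots+o(1))^d$.
In 1972 Larman and Rogers \cite{LR} proved that $\chi(\eucl^d)\leq(3+o(1))^d$, and Prosanov \cite{Prosanov} later found another proof.
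Better colourings are known in small dimensions \cite{ABPR}, but to our knowledge it has remained open whether the base $3$ can be lowered.
According to \cite{Bloom}, Larman and Rogers suggested that the true base might be $2\sqrt2=2.828\ldots$.
Our main result lowers the base, and rules out this value.

\begin{theorem}\label{th1}
For all $d\geq1$,
\[\chi(\eucl^d)\leq 17\,d\ln(6d)\Bigl(\frac{3\sqrt3}{2}\Bigr)^d.\]
\end{theorem}

For arbitrary norms, F\"uredi and Kang \cite{FK} proved the bound $(5+o(1))^d$.
The best bound known to us is $(4+o(1))^d$, due to Kupavskii \cite{Kup}; see also the survey \cite{survey}.
The proof of Theorem~\ref{th1} shows that the Larman--Rogers bound does not depend on the norm at all.

\begin{theorem}\label{th2}
Any $d$-dimensional normed space $X$ satisfies
\[\chi(X)\leq 17\,d\ln(6d)\,3^d.\]
\end{theorem}

We have not tried to optimize the polynomial factors, and we do not determine the true growth rate of $\chi(\eucl^d)$.

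\subsection{Disjoint subfamilies of balls}
Let $F_d$ be the largest number such that any finite family of closed balls in $\eucl^d$ has a pairwise disjoint subfamily covering at least the fraction $F_d$ of the volume of its union.
Define $f_d$ in the same way for families of congruent balls.
Vitali's covering lemma gives $f_d\geq F_d\geq3^{-d}$.
The problem of estimating these constants goes back to R.~Rado \cite{Rado}; see \cite{BDJ} and the survey of Dall'Ara and Dumitrescu \cite{DD}.
Recently Xie and Ge \cite{XG} proved that $f_d=\Omega(d\,3^{-d})$.
Here too, the lower bounds known to us all have base $3$.

\begin{theorem}\label{th3}
For all $d\geq1$,
\[f_d\geq\frac12\Bigl(\frac{3\sqrt3}{2}\Bigr)^{-d}\quad\text{and}\quad
F_d\geq\frac{1}{17\,d\ln(6d)}\Bigl(\frac{3\sqrt3}{2}\Bigr)^{-d}.\]
\end{theorem}

Theorems~\ref{th1}, \ref{th2} and \ref{th3} are proved together in Section~\ref{s3}.

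\subsection{Block colourings}
A \emph{block colouring} of $X$ is a colouring in which each colour class is divided into \emph{blocks}, so that two points of the same colour are at distance less than $1$ if they lie in the same block, and at distance greater than $1$ otherwise.
The colourings in Theorems~\ref{th1} and \ref{th2} are of this kind.
The task is thus to keep the ratio of diameter to separation below $1$ while giving up as little volume as possible.

Our plan has a loose parallel in Swanepoel's bound for subequilateral polytopes \cite{Sw}.
He controls the ratio of the diameter of the vertex set to its least distance, and obtains the least distance as a sum of two equal contributions, one from each end of a segment.
The Brunn--Minkowski inequality then turns the ratio into a count.
We also split the required distance between its two ends.
Each block starts as a ball of full diameter, and two blocks that are too close share the cost of moving apart.
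In high dimensions this is much cheaper than shrinking all Voronoi cells by a factor of $3$, as is done in \cite{LR,Prosanov}.
Trimming neighbouring discs in this symmetric way is the idea of Croft's planar construction \cite{Croft}.
Random centres with deletion of conflicts are familiar from Mat\'ern's hard-core processes \cite{Matern}, and the passage from one dense colour class to a colouring is a covering argument in the style of Erd\H{o}s and Rogers \cite{ER}, also used in \cite{LR}.

The volume argument of \cite[Lemma~1]{Sw} gives the following converse.
Upper bounds for $F_d$ that come from packing problems also appear in \cite{DD}.

\begin{theorem}\label{th4}
Any block colouring of $\eucl^d$ has at least $3^d/\tau_d$ colours.
Also, $F_d\leq f_d\leq\tau_d/3^d$.
\end{theorem}
\begin{proof}
If $x,y\in B$ and $\abs{x-y}>1$, then $x,y\neq o$, and $xy$ is strictly the longest side of the (possibly degenerate) triangle $oxy$.
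Its angle at $o$ then exceeds $\pi/3$.
Hence a unit ball contains at most $\tau_d$ points with pairwise distances greater than $1$.

Consider a block colouring with $k$ colours, and let $A$ be a nonempty block with closure $\overline{A}$.
Since $\overline{A}-\overline{A}\subseteq B$, the Brunn--Minkowski inequality gives $2\vol(\overline{A})^{1/d}\leq\vol(B)^{1/d}$.
The open set $A^+=A+\inter B$ contains $\overline{A}+sB$ for all $0<s<1$.
A second application of the inequality therefore gives
\[\vol(A^+)^{1/d}\geq\vol(\overline{A})^{1/d}+\vol(B)^{1/d}\geq3\vol(\overline{A})^{1/d}.\]
By the first paragraph, no point lies in more than $\tau_d$ of the sets $A^+$ of any one colour.
Only finitely many blocks meet $B(o,R)$.
They cover this ball, and their sets $A^+$ lie in $B(o,R+2)$.
Summing over them we obtain $3^dR^d\leq k\tau_d(R+2)^d$, and we let $R\to\infty$.

For the second statement, take unit balls centred at the points of a finite $\epsi$-net of $B(o,2)$.
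Their union contains $B(o,3-\epsi)$, while at most $\tau_d$ of them are pairwise disjoint.
Now let $\epsi\to0$.
\end{proof}

\section{Separating blocks from both ends}\label{s3}
It is convenient to work with blocks of radius about $1$ and with separation $2$.
For the whole of this section we fix one of the following two settings:
\begin{enumerate}
\item[(a)] $X=\eucl^d$, $t=3/2$ and $\beta=3\sqrt3/2$;
\item[(b)] $X$ is arbitrary, $t=1$ and $\beta=3$.
\end{enumerate}
For a \emph{centre} $c$ and a point $x\in B(c,1)$, define the \emph{shield}
\[S(c,x)=B\bigl(c+t(x-c),\beta\bigr).\]
Since $t\leq\beta$, we always have $c\in S(c,x)$.
All three proofs rest on the next lemma.

\begin{lemma}\label{l1}
Let $x\in B(c,1)$ and $x'\in B(c',1)$, and suppose that $\norm{x-x'}\leq2$.
Then $c'\in S(c,x)$ or $c\in S(c',x')$.
\end{lemma}
\begin{proof}
In setting (b) we have $\norm{c'-x}\leq1+2=3$, so $c'\in S(c,x)$.

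In setting (a), put
\[a_1=x-c,\qquad a_2=c'-x',\qquad a_3=x'-x,\]
and let $z=a_1+a_2+a_3=c'-c$.
The distance from $c'$ to the centre of $S(c,x)$ is $\abs{z-\frac32a_1}$, and the distance from $c$ to the centre of $S(c',x')$ is $\abs{z-\frac32a_2}$.
Now
\begin{align*}
\sum_{i=1}^3\abs{z-\tfrac32a_i}^2
&=3\abs{z}^2-3\ipr{z}{a_1+a_2+a_3}+\frac94\sum_{i=1}^3\abs{a_i}^2\\
&=\frac94\sum_{i=1}^3\abs{a_i}^2\leq\frac94(1+1+4)=2\beta^2.
\end{align*}
Therefore one of the two distances is at most $\beta$.
\end{proof}

Given a set $C\subset X$ of centres and $0<r\leq1$, define for each $c\in C$
\[A_c=\bigl\{x\in B(c,r): S(c,x)\cap C=\{c\}\bigr\},\]
and let $A(C,r)=\bigcup_{c\in C}A_c$.
By Lemma~\ref{l1},
\begin{equation}\label{blocks}
\text{if $x\in A_c$ and $x'\in A_{c'}$, then}\quad
\begin{cases}
\norm{x-x'}\leq2r&\text{if }c=c',\\
\norm{x-x'}>2&\text{if }c\neq c'.
\end{cases}
\end{equation}
It remains to choose $C$ so that $A(C,r)$ is large.
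Take coordinates satisfying \eqref{auerbach}, and let $\Lambda=12\Z^d$.

\begin{lemma}\label{l2}
Let $0<r\leq1$.
There is a random set $C$, invariant under translation by $\Lambda$, such that each $x\in X$ belongs to $A(C,r)$ with probability at least $\frac14(r/\beta)^d$.
\end{lemma}
\begin{proof}
Let $p=\beta^d\vol(B)/12^d$.
Since $B\subseteq[-1,1]^d$ and $\beta\leq3$, we have $p\leq1/2$.
Let $n=\lceil1/p\rceil$, choose $c_1,\dots,c_n$ independently and uniformly from $[0,12)^d$, and put $C=\{c_1,\dots,c_n\}+\Lambda$.

Nonzero vectors of $\Lambda$ have norm at least $12$.
Thus a given ball of radius $\rho\leq3$ contains at most one point of the coset $c_i+\Lambda$, and it contains one with probability $p(\rho/\beta)^d$.

Fix $x$.
Let $E_i$ be the event that $c_i+\Lambda$ has a point $c$ in $B(x,r)$, and that no $c_j+\Lambda$ with $j\neq i$ meets $S(c,x)$.
The only point of $c_i+\Lambda$ in $S(c,x)$ is $c$ itself, so $E_i$ implies $x\in A_c$.
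Conditioning on $c_i$, we find that $E_i$ has probability $p(r/\beta)^d(1-p)^{n-1}$.
The events $E_1,\dots,E_n$ are pairwise disjoint, by Lemma~\ref{l1} with $x'=x$.
Finally, $np\geq1$, and $(1-p)^{n-1}\geq(1-p)^{1/p}\geq1/4$ because $p\leq1/2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th1} and \ref{th2}]
Let $r=1-\frac1{2d}$, so that $r^d\geq1/2$.
Let $h=\frac1{3d^2}$ and $\Gamma=h\Z^d$.
Then $\Lambda$ is a sublattice of $\Gamma$ of index $(6d)^{2d}$.
Put
\[k=\lceil16\,d\ln(6d)\beta^d\rceil\leq17\,d\ln(6d)\beta^d,\]
and let $C_1,\dots,C_k$ be independent copies of the random set in Lemma~\ref{l2}.
The probability that a given point lies in none of the sets $A(C_j,r)$ is at most
\[\bigl(1-\tfrac18\beta^{-d}\bigr)^k<\exp\bigl(-\tfrac18k\beta^{-d}\bigr)\leq(6d)^{-2d}.\]
These sets are invariant under $\Lambda$.
A union bound over the cosets of $\Lambda$ in $\Gamma$ now shows that we may fix $C_1,\dots,C_k$ so that
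\[\Gamma\subseteq A(C_1,r)\cup\dots\cup A(C_k,r).\]

For $x\in X$, let $\bar x$ be the point of $\Gamma$ with $x-\bar x\in[-h/2,h/2)^d$.
By \eqref{auerbach}, $\norm{x-\bar x}\leq dh/2=\frac1{6d}$.
Give $x$ as colour the least $j$ such that $\bar x\in A(C_j,r)$.
Suppose that $x$ and $y$ both have colour $j$, say $\bar x\in A_c$ and $\bar y\in A_{c'}$ with $c,c'\in C_j$.
It follows from \eqref{blocks} that
\[\norm{x-y}\leq2-\frac{2}{3d}\quad\text{if }c=c',\qquad
\norm{x-y}>2-\frac{1}{3d}\quad\text{if }c\neq c'.\]
After dividing all distances by $2-\frac1{2d}$ we have a block colouring with at most $k$ colours.
Setting (a) gives Theorem~\ref{th1}, and setting (b) gives Theorem~\ref{th2}.
\end{proof}

For Theorem~\ref{th3} we combine Lemma~\ref{l1} with the following weighted form of Tur\'an's theorem, which is the result of \cite{MS} applied to the complementary graph.

\begin{mstheorem}
Let $G$ be a finite nonempty graph with independence number $\alpha$, and give each vertex $x$ a weight $w_x\geq0$.
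Then
\[\sum_{x\simeq y}w_xw_y\geq\frac1\alpha\Bigl(\sum_xw_x\Bigr)^2,\]
where the sum on the left is over all ordered pairs of equal or adjacent vertices.
\end{mstheorem}

\begin{proof}[Proof of Theorem~\ref{th3}]
We work in setting (a).
First consider unit balls, with finite set of centres $V$ and union $U$.
Partition $U$ into measurable sets $U_x\subseteq B(x,1)$, $x\in V$, and write $\pi(c)=x$ if $c\in U_x$.
Join distinct $x,y\in V$ if $\abs{x-y}\leq2$, so that independent sets correspond to pairwise disjoint subfamilies.
Let $w_x=\vol(U_x)$.
Then $\sum_{x\simeq y}w_xw_y$ is the $2d$-dimensional measure of
\[\bigl\{(c,c')\in U\times U:\abs{\pi(c)-\pi(c')}\leq2\bigr\}.\]
By Lemma~\ref{l1}, each pair in this set satisfies $c'\in S(c,\pi(c))$ or $c\in S(c',\pi(c'))$.
By Fubini's theorem, each of these two conditions defines a subset of $U\times U$ of measure at most $\beta^d\vol(B)\vol(U)$.
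The Motzkin--Straus Theorem gives
\[\frac{\vol(U)^2}{\alpha}\leq2\beta^d\vol(B)\vol(U),\]
that is, $\alpha\vol(B)\geq\frac12\beta^{-d}\vol(U)$.
This is the bound for $f_d$.

We reduce the general case to this one by separating scales, a known device (see \cite{DD}).
Let $U$ now be the union of an arbitrary finite family of balls.
Put
\[\theta=1+\frac1d,\qquad m=1+\lceil(d+1)\ln(2d)\rceil.\]
Then $\theta^d<e$, $\theta^{m-1}\geq2d$ and $m\leq2d\ln(6d)$.
Say that a ball has \emph{level} $j\in\Z$ if its radius lies in $(\theta^{-j-1},\theta^{-j}]$.
For some residue class modulo $m$, the balls with level in this class have a union $U'$ with $\vol(U')\geq\vol(U)/m$.

Go through the levels $j$ of this class in increasing order.
At level $j$, discard the balls that meet a ball chosen earlier, and let $U_j$ be the union of the remaining ones.
Enlarge these concentrically to radius $\theta^{-j}$, apply the congruent case, and choose one original ball for each ball of the resulting disjoint subfamily.
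The balls chosen at level $j$ have total volume at least $\vol(U_j)/(2e\beta^d)$.

All chosen balls are pairwise disjoint; let $W$ be their total volume.
A discarded ball meets some chosen ball $B(x,\rho)$ and has radius at most $\rho\,\theta^{-(m-1)}\leq\rho/(2d)$.
It is therefore contained in $B(x,\theta\rho)$.
Consequently,
\[\vol(U')\leq\sum_j\vol(U_j)+\theta^dW\leq(2e\beta^d+e)W\leq3e\beta^dW.\]
Since $3em\leq6e\,d\ln(6d)<17\,d\ln(6d)$, the bound for $F_d$ follows.
\end{proof}

\section{Concluding remarks}

\subsection{Sharpness of Lemma~\ref{l1} and of the base}
Let $d\geq2$.
In neither setting can $\beta$ be decreased in Lemma~\ref{l1}, whatever the value of $t$.
We use the notation of its proof.
In $\eucl^d$, let $a_1,a_2$ be unit vectors at an angle of $2\pi/3$, and let $a_3=2(a_1+a_2)$.
Then $\abs{z-ta_i}^2=9-3t+t^2\geq27/4$ for $i=1,2$.
In the maximum norm, let $a_1,a_2$ be two coordinate vectors, and again $a_3=2(a_1+a_2)$.
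Then $\norm{z-ta_i}\geq3$ for $i=1,2$.

There is also a more serious obstacle.
The bound of Chabauty, Shannon and Wyner (see \cite{Wyner}) states that $\tau_d\geq(2/\sqrt3+o(1))^d$.
As far as we know, it has been improved only by polynomial factors (see for instance \cite{JJP}).
Note that
\[\frac{3}{2/\sqrt3}=\frac{3\sqrt3}{2}.\]
By Theorem~\ref{th4}, any improvement of the base in Theorem~\ref{th3} would improve the base of the Chabauty--Shannon--Wyner bound.
The same holds for any improvement of the base in Theorem~\ref{th1} by means of block colourings.
Thus, if $\tau_d=(2/\sqrt3+o(1))^d$, then $1/f_d$, $1/F_d$ and the least number of colours in a block colouring of $\eucl^d$ all equal $(\frac{3\sqrt3}{2}+o(1))^d$.
Theorem~\ref{th4} says nothing about other colourings.

\subsection{Subsets of a ball that avoid the unit distance}
Larman and Rogers \cite{LR} conjectured that a closed subset of the Euclidean unit ball with no two points at distance $1$ has volume less than $2^{-d}\vol(B)$.
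De Oliveira Filho and Vallentin \cite{OV} disproved this with sets that exceed the conjectured bound by a bounded factor.
Lemma~\ref{l1} shows that the conjecture fails by an exponential factor, since $\sqrt{7/27}=0.509\ldots$.

\begin{theorem}\label{th5}
The unit ball of $\eucl^d$ has a closed subset of volume at least $(\sqrt{7/27}-o(1))^d\vol(B)$ in which no two points are at distance $1$.
\end{theorem}
\begin{proof}
We construct a measurable subset of $B(o,2)$ that avoids the distance $2$.
Scaling and inner regularity then give a closed set as required.

Fix $0<\epsi<1/28$ and let $D=B(o,\sqrt3)$.
Call a pair $(c,v)\in D\times\inter B$ \emph{good} if
\[\ipr{c}{v}\leq0\quad\text{and}\quad\abs{c+\tfrac32v}^2\geq\tfrac{21}{4}-\epsi.\]
Let $c$ and $v$ be independent and uniformly distributed.
The first condition has probability $1/2$.
As $d\to\infty$ we have $\abs{c}^2\to3$, $\abs{v}^2\to1$ and $\ipr{c}{v}\to0$ in probability, so the second has probability tending to $1$.
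Hence, for large $d$, the pair is good with probability at least $1/3$.

Let $(c,v)$ be good.
Then $c+v\in B(o,2)$.
With $y=c+\frac32v$, and with shields as in setting (a), each $z\in D\cap S(c,c+v)$ satisfies
\[\abs{z-\tfrac17y}^2=\tfrac67\abs{z}^2+\tfrac17\abs{z-y}^2-\tfrac6{49}\abs{y}^2
\leq\tfrac{18}{7}+\tfrac{27}{28}-\tfrac{9}{14}+\epsi=\tfrac{81}{28}+\epsi.\]
A uniformly distributed point of $D$ therefore lies in $S(c,c+v)$ with probability at most $p=(\frac{27}{28}+\epsi)^{d/2}$.

Choose $n=\lceil1/(2p)\rceil$ points $c_1,\dots,c_n$ independently and uniformly from $D$.
Let $A_i$ consist of all $c_i+v$ such that $(c_i,v)$ is good and $S(c_i,c_i+v)$ contains no $c_j$ with $j\neq i$.
Since $(n-1)p<1/2$, the expected volume of $A_i$ is at least $\vol(B)/6$.
Distances within $A_i$ are less than $2$, and by Lemma~\ref{l1} distances between different $A_i$ are greater than $2$.
So, for some choice of the centres, $A_1\cup\dots\cup A_n$ avoids the distance $2$ and has volume at least
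\[\frac{\vol(B)}{12p}=\frac1{12}\Bigl(\frac{27}{7}+4\epsi\Bigr)^{-d/2}\vol(B(o,2)).\]
As $\epsi$ may be taken arbitrarily small, the theorem follows.
\end{proof}

\end{document}
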